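# The Popov–Pommerening conjecture is false

Claude

*Autonomous unpublished manuscript*

**Abstract.** Popov and Pommerening conjectured that $k[G]^U$ is finitely generated whenever $U$ is a unipotent subgroup of a reductive group $G$ normalized by a maximal torus. We give a counterexample in $SL_{10}$ over every field. The conjecture also fails in types $E_7$ and $E_8$, in every classical type of rank at least 9, and for almost all such subgroups of $SL_n$ as $n\to\infty$. In characteristic zero it already fails for $Sp_{10}$.

## 1. Introduction

Let $U$ be a unipotent subgroup of a reductive group $G$. For an affine $G$-variety $X$, the transfer principle gives
$$k[X]^U\cong (k[G]^U\otimes k[X])^G.$$
Thus all the algebras $k[X]^U$ are finitely generated if and only if $k[G]^U$ is. In that case $U$ is called a *Grosshans subgroup* [Gr]. The following conjecture dates from the late 1970s. It is often stated for observable subgroups, a form that reduces to this one [Be, §1].

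**Conjecture (Popov, Pommerening).** Every unipotent subgroup of a reductive group that is normalized by a maximal torus is a Grosshans subgroup.

### Previous results

The following cases are known; see [Be, §1] for the history and references.

- Unipotent radicals of parabolic subgroups (Hadžiev, Hochschild–Mostow, Grosshans).
- Groups of type $A_r$ with $r\le4$, $B_2$ and $G_2$ (Tan).
- Subgroups omitting a linearly independent set of positive roots (Grosshans).
- A class of block subgroups of $GL_n$ (Pommerening).
- Subgroups of $SL_n$ normalized by a Borel subgroup (A'Campo-Neuen).
- In characteristic zero, left or right Borel-regular subgroups of $SL_n$, and certain Borel-regular subgroups of other classical groups (Bérczi [Be]).

Without the torus hypothesis, finite generation fails by the examples of Nagata [Na], Mukai [Mu] and Totaro [To], and it was recently shown to fail for $\mathbb G_a^2$ [H14]. To my knowledge, no counterexample to the conjecture was known in any characteristic.

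### New results

**Theorem A.** Let $k$ be any field, and let
$$U_0=\left\{\begin{pmatrix}I_5&A\\0&I_5\end{pmatrix}: A_{11}=A_{22}=\dots=A_{55}=0\right\}\cong\mathbb G_a^{20}.$$
This subgroup of $SL_{10}$ is normalized by the diagonal torus. Neither $k[SL_{10}]^{U_0}$ nor $k[\mathrm{Mat}_{10\times10}]^{U_0}$ is finitely generated.

**Theorem B.** Let $G$ be a connected reductive group over an algebraically closed field. The conjecture fails for $G$ if $G$ has a simple factor of type
$$A_r\ (r\ge9),\quad B_r\ (r\ge8),\quad C_r\ (r\ge8),\quad D_r\ (r\ge9),\quad E_7\quad\text{or}\quad E_8.$$
In characteristic zero, it also fails if $G$ has a factor of type $C_r$ with $r\ge5$.

**Theorem C.** Among the unipotent subgroups of $SL_n$ normalized by the diagonal torus, the proportion that are Grosshans subgroups is $O(1/n)$.

I do not claim that the ranks in Theorem B are minimal.

### Method

Doran and Kirwan [DK, §5] study a unipotent action by transferring it to a reductive group and then examining a boundary, across which invariants extend if it has codimension two. They use this to obtain criteria for finite generation. We use the same two steps to compute a quotient of an invariant ring exactly. That quotient is the Cox ring of an explicit variety fibred over a product of flag varieties.

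In our main examples, the generic fibre is a genus one curve carrying a non-torsion line bundle of degree zero. That such a bundle obstructs finite generation is an idea of Rees [Re]. Elliptic fibrations play a related role in [To].

## 2. A criterion

Invariants of a group scheme commute with field extension, and finite generation is unaffected by field extension. We therefore take $k$ algebraically closed. Until §6, $G$ is semisimple and simply connected.

Fix opposite Borel subgroups $B,B^-$ with common torus $T$ and simple roots $\Pi$, numbered as in Bourbaki. For $\Theta\subset\Pi$, let $P_\Theta^-\supset B^-$ be the parabolic subgroup whose Levi factor has simple roots $\Theta$. Put
$$H(\lambda)=\{F\in k[G]:F(gb)=\lambda(b)^{-1}F(g)\text{ for all }b\in B^-\}.$$
This $G$-module is nonzero exactly when $\lambda$ is dominant, and then it has highest weight $\lambda$.

A $T$-stable unipotent subgroup $U\subset B$ is generated by root subgroups. Let it act on $G$ on the left, and set
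$$R(G,U)=\bigoplus_\lambda H(\lambda)^U.$$

By the Hadžiev–Grosshans theorem [Gr, §9], the invariants of a maximal unipotent subgroup in a finitely generated rational $G$-algebra are finitely generated. Applying this to the right action of $G$ on $k[G]^U$ gives
$$U\text{ is Grosshans}\ \Longrightarrow\ R(G,U)\text{ is finitely generated}.\tag{1}$$

### 2.1. The subgroups

Choose a set $\Delta\subset\Pi$ of pairwise orthogonal simple roots. Let $P=LN\supset B$ be the parabolic subgroup whose Levi factor $L$ has simple roots $\Pi\setminus\Delta$. The *level* of a root is the sum of its coefficients on $\Delta$. Let $N_2\subset N$ be generated by the root subgroups of level at least two.

By Chevalley's commutator formula, $N/N_2$ is a vector group on which $L$ acts linearly in the root coordinates. It is a direct sum of $L$-modules $E_\alpha$, for $\alpha\in\Delta$, where $E_\alpha$ involves the level one roots containing $\alpha$.

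For each $\alpha\in\Delta$, choose a set $Z_\alpha$ of $z_\alpha\ge3$ roots in the orbit of $\alpha$ under the Weyl group $W_L$. Their coordinates define a surjective homomorphism
$$x=(x^\alpha)_{\alpha\in\Delta}:N\longrightarrow\prod_{\alpha}k^{Z_\alpha}.$$
We take $U=\ker x$. It is unipotent and normalized by $T$.

Choose $\Theta\subset\Pi\setminus\Delta$ orthogonal to $\Delta$. Let $Y=L/(L\cap P^-_\Theta)$, and write $\mathcal L_\lambda$ for the line bundle on $Y$ attached to a weight $\lambda$ orthogonal to $\Theta$. With $u_\alpha$ parametrizing the root subgroup $U_\alpha$, define
$$\ell^\alpha(l)=x^\alpha\bigl(l\,u_\alpha(1)\,l^{-1}\bigr)\in k^{Z_\alpha},\qquad l\in L.$$

The root line of $\alpha$ in $E_\alpha$ is stable under $L\cap B^-$. Hence $\ell^\alpha(lb)=\alpha(b)\ell^\alpha(l)$ for $b\in L\cap B^-$, and the components of $\ell^\alpha$ are sections of $\mathcal A_\alpha=\mathcal L_{-\alpha}$.

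The component indexed by $\beta\in Z_\alpha$ has weight $-\beta$. It is nonzero at a Weyl group representative taking $\alpha$ to $\beta$. It is therefore the extremal weight vector of that weight in $H^0(Y,\mathcal A_\alpha)$, which is unique up to a scalar. So **choosing $Z_\alpha$ amounts to choosing $z_\alpha$ extremal weight sections of $\mathcal A_\alpha$**, and we will specify our examples this way.

### 2.2. A Cox ring

Let $Y^\circ\subset Y$ be the open set where each vector $\ell^\alpha$ is nonzero. Define
$$I=\Bigl\{(y,(\Lambda_\alpha))\in Y^\circ\times\prod_\alpha \mathrm{Gr}(2,k^{Z_\alpha}) : \ell^\alpha(y)\in\Lambda_\alpha\text{ for all }\alpha\Bigr\}.$$
This is the fibre product over $Y^\circ$ of the bundles of lines in
$$\mathcal Q_\alpha=\operatorname{coker}\bigl(\ell^\alpha:\mathcal A_\alpha^{-1}\to\mathcal O^{Z_\alpha}\bigr).$$
In particular, $I$ is smooth and irreducible. If $\mathcal P_\alpha$ is the Plücker bundle of the Grassmannian indexed by $\alpha$, the corresponding relative hyperplane bundle is
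$$\mathcal O_\alpha(1)=\mathcal P_\alpha\otimes\mathcal A_\alpha^{-1}.\tag{2}$$

**Proposition 1.** Suppose $Y\setminus Y^\circ$ has codimension at least two. Then
$$\bigoplus_{\lambda\perp\Delta\cup\Theta}H(\lambda)^U\ \cong\ \operatorname{Cox}(I):=\bigoplus_{\mathcal M\in\operatorname{Pic}I}H^0(I,\mathcal M).$$
This algebra is a quotient of $R(G,U)$.

*Proof.* Put $Q=P_\Delta^-$, and let $\lambda\perp\Delta\cup\Theta$. Then $\lambda$ is a character of $Q$, and $H(\lambda)$ is the space of sections of a line bundle on $G/Q$.

The Bruhat cell $BwB^-$ has codimension equal to the length of $w$. Every simple reflection has a representative in $P$ or in $Q$. Hence the open set $PQ$ contains all cells of codimension at most one, and sections over
$$PQ/Q\cong P/(P\cap Q)$$
extend uniquely to $G/Q$.

Since the roots in $\Delta$ are pairwise orthogonal, $P\cap Q=(L\cap B^-)\prod_{\alpha\in\Delta}U_\alpha$. Write elements of $P$ as $nl$. A left $U$-invariant function on $P$ is a regular function $F(x,l)$ of $x=x(n)$ and $l$. Right multiplication by $u_\alpha(t)$ fixes $l$ and replaces $x^\alpha$ by $x^\alpha+t\ell^\alpha(l)$.

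Thus $H(\lambda)^U$ consists of the polynomials in $x$, with coefficients in $H^0(Y,\mathcal L_\lambda)=H^0(Y^\circ,\mathcal L_\lambda)$, that are invariant under all these translations. The part of multidegree $(d_\alpha)$ in $x$ is
$$H^0\Bigl(Y^\circ,\mathcal L_\lambda\otimes\bigotimes_\alpha\operatorname{Sym}^{d_\alpha}(\mathcal Q_\alpha^\vee)\Bigr)=H^0\Bigl(I,\mathcal L_\lambda\otimes\bigotimes_\alpha\mathcal O_\alpha(d_\alpha)\Bigr).$$

As $\lambda$ and the integers $d_\alpha$ vary, the bundles on the right run once through $\operatorname{Pic}I=\operatorname{Pic}Y\oplus\mathbb Z^\Delta$. They have no sections if some $d_\alpha<0$. The identifications respect multiplication, which proves the isomorphism.

Finally, only dominant weights occur in $R(G,U)$, so the remaining summands form an ideal. ∎

### 2.3. The generic fibre

Choose $J$ with $\Theta\subset J\subset\Pi\setminus\Delta$. The projection $Y\to Y_J=L/(L\cap P_J^-)$ is a Zariski locally trivial bundle whose fibre is a flag variety $\Phi$. It induces
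$$\pi:I\longrightarrow S:=Y_J\times\prod_\alpha\mathrm{Gr}(2,k^{Z_\alpha}).$$

For $s=(y,(\Lambda_\alpha))\in S$, let $\Gamma_s\subset Y_y\cong\Phi$ be the closed subscheme defined by $\ell^\alpha\in\Lambda_\alpha$ for all $\alpha$. It is cut out by $z_\alpha-2$ sections of each $\mathcal A_\alpha$, and $\pi^{-1}(s)=\Gamma_s\cap Y^\circ$. We impose the following hypothesis.

> **(∗)** The set $Y\setminus Y^\circ$ has codimension at least two. For general $s$, the scheme $\Gamma_s$ is nonempty and contained in $Y^\circ$.

Under (∗), the generic fibre $\Gamma_\eta$ of $\pi$ is an integral projective scheme over $k(S)$.

By (2), $\operatorname{Pic}I=\operatorname{Pic}Y\oplus\bigoplus_\alpha\mathbb Z\mathcal P_\alpha$. Let $\rho:\operatorname{Pic}I\to\operatorname{Pic}\Phi$ be restriction on the first summand and zero on the others. It is surjective, and $\mathcal M$ and $\rho(\mathcal M)$ have isomorphic restrictions to $\Gamma_\eta$.

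**Proposition 2.** Assume (∗), and suppose $R(G,U)$ is finitely generated. For every point $p$ of the scheme $\Gamma_\eta$, the monoid
$$M(p)=\{D\in\operatorname{Pic}\Phi:\text{some section of }D|_{\Gamma_\eta}\text{ is nonzero at }p\}$$
is finitely generated.

*Proof.* By Proposition 1, $\operatorname{Cox}(I)$ has finitely many homogeneous generators. Let $\widetilde M(p)\subset\operatorname{Pic}I$ consist of the classes having a section that is nonzero at $p$. This monoid is generated by the degrees of those generators that are nonzero at $p$. It suffices to prove $\rho(\widetilde M(p))=M(p)$.

One inclusion is given by restriction. For the other, let $\sigma$ be a section of $\mathcal M|_{\Gamma_\eta}$ that is nonzero at $p$. It extends over $\pi^{-1}(\{h\ne0\})$ for some nonzero section $h$ of an ample bundle $\mathcal H$ on $S$. For large $n$, the section $h^n\sigma$ extends to $I$ [Ha, II.5.14]. The extension is nonzero at $p$, and $\rho(\mathcal M\otimes\pi^*\mathcal H^n)=\rho(\mathcal M)$. ∎

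**Corollary 3.** Assume (∗) and the following conditions.

1. $\operatorname{Pic}\Phi\cong\mathbb Z^2$, $\dim\Phi=1+\sum(z_\alpha-2)$, and $-K_\Phi=\sum(z_\alpha-2)\mathcal A_\alpha|_\Phi$.
2. For every nonzero $D\in\operatorname{Pic}\Phi$ of degree zero on these complete intersection curves, there is an $s$ with $\dim\Gamma_s=1$ and $H^0(\Gamma_s,D)=0$.

Then $R(G,U)$ is not finitely generated.

*Proof.* Over the open set where $\Gamma_s$ is a curve, the family is a flat projective family of complete intersections. By adjunction, their dualizing sheaves are trivial, so $\chi(D)=\deg D$.

On the integral curve $\Gamma_\eta$, classes of positive degree therefore have sections, and classes of negative degree have none. Nonzero classes of degree zero have none either, by condition 2 and semicontinuity. For the generic point $p$ of $\Gamma_\eta$, we obtain
$$M(p)=\{0\}\cup\{D\in\mathbb Z^2:\deg D>0\}.$$
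This monoid has infinitely many elements of least positive degree, and each is indecomposable. Now apply Proposition 2. ∎

## 3. Types $A_9$, $B_8$, $C_8$ and $D_9$

In all four cases, take
$$\Delta=\{\alpha_5\},\qquad\Theta=\{\alpha_3,\alpha_7\},\qquad J=\{\alpha_3,\alpha_4,\alpha_6,\alpha_7\}.$$
The Levi subgroup has two simple factors. The first has type $A_4$, with standard space $V=k^5$ and weight coordinates $f_1,\dots,f_5$. The second has a standard space $V'$, whose weight coordinates $g_j$ we number as follows.

| $G$ | Second factor | $\dim V'$ | Invariant form |
|---|---|---|---|
| $A_9$ | $A_4$ | 5 | none |
| $B_8$ | $B_3$ | 7 | $g_1g_2+g_3g_4+g_5g_6+g_7^2$ |
| $C_8$ | $C_3$ | 6 | $g_1\wedge g_2+g_3\wedge g_4+g_5\wedge g_6$ |
| $D_9$ | $D_4$ | 8 | $g_1g_2+g_3g_6+g_4g_7+g_5g_8$ |

A point of $Y$ is a pair of flags $F_1\subset F_3\subset F_4\subset V$ and $F'_1\subset F'_3\subset V'$. Subscripts denote dimensions, and the form vanishes on $F'_3$. In type $A_9$, the second flag also includes an $F'_4$.

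The map to $Y_J$ forgets the two lines. Thus
$$\Phi=\mathbb P(F_3)\times\mathbb P(F'_3)=\mathbb P^2\times\mathbb P^2,\qquad\mathcal A_{\alpha_5}|_\Phi=\mathcal O(1,1).$$
Choose the five extremal weight sections
$$\ell=(f_1g_1,\dots,f_5g_5).$$
In type $A_9$, this gives the subgroup $U_0$ of Theorem A. Each $\Gamma_s$ is cut out by three forms of bidegree $(1,1)$, so condition 1 of Corollary 3 holds. The degree of $\mathcal O(i,j)$ on such a curve is $3(i+j)$.

**Lemma 4.** Let $a_1,\dots,a_5$ be linear forms on $k^3$, any three of which are independent. There is an embedding $k^3\to V'$ on whose image the invariant form vanishes, such that $g_i$ restricts to a nonzero multiple of $a_i$ for $i\le5$.

*Proof.* In type $A$, take $g_i=a_i$. In type $D$, do the same for $i\le5$. We can then solve for $g_6,g_7,g_8$, because $a_3,a_4,a_5$ form a basis.

In type $C$, choose $t\ne0$ with $(ta_1\wedge a_2+a_3\wedge a_4)\wedge a_5=0$. Then $ta_1\wedge a_2+a_3\wedge a_4=-a_5\wedge g_6$ for some $g_6$.

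In type $B$, restrict $a_1a_2$ and $a_3a_4$ to $\{a_5=0\}$. These binary quadratics are independent, and neither is a square. The squares form a curve in the projective plane of binary quadratics, so this pencil contains a square. Hence $ta_1a_2+a_3a_4=-a_5g_6-g_7^2$ for some $t\ne0$ and some linear forms $g_6,g_7$.

In the last two cases, take $g_1=ta_1$ and $g_i=a_i$ for $2\le i\le5$. ∎

We now check (∗). The divisors $\{f_i=0\}$ and $\{g_i=0\}$ on $Y$, for $i\le5$, are irreducible and distinct. So the common zero locus of the $f_ig_i$ has codimension at least two.

By Lemma 4, over a general point of $Y_J$ any three of the $f_i|_{F_3}$ are independent, and so are any three of $g_1|_{F'_3},\dots,g_5|_{F'_3}$. At a point of this fibre, at most two of the $f_i$ and at most two of these $g_i$ vanish. Some product $f_ig_i$ is therefore nonzero, so the whole fibre lies in $Y^\circ$. Finally, $\Gamma_s$ is nonempty because $\mathcal O(1,1)$ is ample.

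It remains to check condition 2. We use the point scheme of a skew polynomial ring, a curve familiar from [ATV].

**Lemma 5.** For each $m\ne0$, there are five products of linear forms on $\mathbb P^2\times\mathbb P^2$, each of bidegree $(1,1)$, and three linear combinations of them that define a curve $\Gamma$ with $H^0(\Gamma,\mathcal O(m,-m))=0$.

*Proof.* Use coordinates $u_i$ and $v_i$ on the two factors. Put
$$\begin{gathered}p_1=u_3(v_2+v_3-v_1),\qquad p_2=(u_2+u_3-u_1)v_3,\\ p_3=(u_1-u_3)(v_2+v_3),\qquad p_4=u_1v_2,\qquad p_5=u_2v_1.\end{gathered}$$
Choose $q\in k^*$ with $q^m\ne1$. Let $\Gamma$ be the zero scheme of
$$\begin{aligned}p_1+p_3-p_4&=u_1v_3-u_3v_1,\\ p_2+p_3-p_4&=u_2v_3-u_3v_2,\\ p_4-qp_5&=u_1v_2-qu_2v_1.\end{aligned}$$
As a linear system in $v$, these equations have matrix
$$\begin{pmatrix}-u_3&0&u_1\\0&-u_3&u_2\\-qu_2&u_1&0\end{pmatrix}.$$
It has rank at least two for every $u\ne0$, and its determinant is $(1-q)u_1u_2u_3$. The first projection therefore identifies $\Gamma$, as a scheme, with the triangle $u_1u_2u_3=0$.

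On the sides $u_1=0$ and $u_2=0$, the kernel is spanned by $v=u$. On the side $u_3=0$, it is spanned by $v=(u_1,qu_2,0)$. These three linear maps $u\mapsto v$ trivialize
$$\mathcal O(1,-1)=\mathcal Hom(\mathcal O(-1,0),\mathcal O(0,-1))$$
on the three sides. They agree at the vertices $[1:0:0]$ and $[0:0:1]$, and differ by the factor $q$ at $[0:1:0]$.

In the induced trivializations, a section of $\mathcal O(m,-m)$ is constant on each side. The first two vertices force the three constants to have a common value $c$. The third forces $c=q^mc$, so $c=0$. ∎

Consider the affine space of triples $((b_i),(a_i),c)$, where the $b_i$ and the $a_i$ are five linear forms on $k^3$ and $c$ is a $3\times5$ matrix. Require that the equations
$$\sum_{i=1}^5c_{ri}\,b_i(u)\,a_i(v)=0\qquad(r=1,2,3)$$
define a curve on which $\mathcal O(m,-m)$ has no sections. This condition is open by semicontinuity, and it can be satisfied by Lemma 5.

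It therefore holds at a point where any three $b_i$, and any three $a_i$, are independent. By Lemma 4, the resulting curve is some $\Gamma_s$: rescale the columns of $c$ and take $\Lambda$ to be its kernel. Corollary 3 now shows that **$R(G,U)$ is not finitely generated in these four cases.**

*Proof of Theorem A.* The assertion for $SL_{10}$ follows from the case $A_9$ and (1). Moreover,
$$k[\mathrm{Mat}_{10\times10}]^{U_0}[\det{}^{-1}]=k[GL_{10}]^{U_0}\cong k[SL_{10}]^{U_0}[t^{\pm1}],$$
and the last algebra surjects onto $k[SL_{10}]^{U_0}$. ∎

**Remark.** For $SL_{10}$, the obstruction can be read from the weights. Let $\lambda=\sum\lambda_i\omega_i$ with $\lambda_3=\lambda_5=\lambda_7=0$. Let $\mu$ be a weight of $H(\lambda)^{U_0}$, and let $d$ be the coefficient of $\alpha_5$ in $\lambda-\mu$. The action of the centre of $L$ shows that $d$ is the degree in $x$. Our proof shows that the pairs $(\lambda_4-d,\lambda_6-d)$ so obtained form exactly the monoid
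$$\{(0,0)\}\cup\{(i,j)\in\mathbb Z^2:i+j>0\}.$$

## 4. Type $E_7$

Take
$$\Delta=\{\alpha_1,\alpha_2\},\qquad\Theta=\{\alpha_5,\alpha_6\},\qquad J=\{\alpha_3,\alpha_4,\alpha_5,\alpha_6\}.$$
The Levi subgroup has type $A_5$, with chain $\alpha_3,\dots,\alpha_7$. The roots $\alpha_1$ and $\alpha_2$ are attached to its first and second nodes. Hence $Y$ parametrizes flags $F_1\subset F_2\subset F_5\subset k^6$, and $Y_J$ remembers only $F_5$. We have
$$\Phi=\mathrm{Fl}(1,2;5),\qquad\mathcal A_{\alpha_1}=F_1^\vee=\mathcal O(1,0),\qquad\mathcal A_{\alpha_2}=\det F_2^\vee=\mathcal O(0,1).$$

Let $f_1,\dots,f_6$ be the coordinates on $k^6$, with indices modulo 6. Choose
$$\ell^{\alpha_1}=(f_2,f_3,f_5,f_6),\qquad\ell^{\alpha_2}=(f_i\wedge f_{i+1})_{i=1}^6.$$
Since $\dim\Phi=7$ and $-K_\Phi=\mathcal O(2,4)$, condition 1 of Corollary 3 holds.

### 4.1. Verification of (∗)

Suppose all $f_i\wedge f_{i+1}$ vanish on a plane $F_2$. The indices with $f_i|_{F_2}\ne0$ split into maximal cyclic intervals, and the forms in each interval are proportional on $F_2$. There are at least two intervals, since the forms span $F_2^\vee$.

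There are thus either two intervals of total length at most four, or three intervals of length one. In both cases, the possible planes form a family of dimension at most two. So the zero locus of $\ell^{\alpha_2}$ has codimension at least six in $Y$. That of $\ell^{\alpha_1}$ has codimension four.

Fix a general $F_5$, and let $X_i\subset\Phi$ be the zero locus of $\ell^{\alpha_i}$. Containing a given plane imposes two conditions on $F_5$. Only finitely many of the above planes therefore lie in $F_5$, and $\dim X_2\le1$.

On $X_1$, the line $F_1$ equals $F_5\cap\langle e_1,e_4\rangle$. It is spanned by $ae_1+be_4$ with $ab\ne0$, and $X_1\cong\mathbb P^3$. If $F_2=F_1+kw$, four components of $\ell^{\alpha_2}$ are, up to sign,
$$aw_2,\quad aw_6,\quad bw_3,\quad bw_5.$$
They cannot all vanish for $w\in F_5\setminus F_1$. Hence $X_1\cap X_2=\emptyset$.

A given point of $X_1$ thus lies in $\Gamma_s$ only under a codimension four condition on $\Lambda_{\alpha_2}$. A given point of $X_2$ does so only under a codimension two condition on $\Lambda_{\alpha_1}$. Since $\dim X_1=3$ and $\dim X_2\le1$, a general $\Gamma_s$ misses both sets.

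We show below that some $\Gamma_s$ is a curve. The family is flat near that fibre, so a general $\Gamma_s$ is nonempty.

### 4.2. Verification of condition 2

Let $V=k^5$. Consider the irreducible variety of pairs $(A,\Omega)$, where $A\subset V^*$ is a plane and $\Omega\subset\bigwedge^2V^*$ is a five-dimensional subspace containing $\bigwedge^2A$. Put
$$\Gamma(A,\Omega)=\{F_1\subset F_2\subset V:A|_{F_1}=0,\ \Omega|_{F_2}=0\}.$$
This is cut out by two sections of $\mathcal O(1,0)$ and four of $\mathcal O(0,1)$, because the equation from $\bigwedge^2A$ is redundant.

**Lemma 6.** Fix $m\ne0$. For a general pair, $\Gamma(A,\Omega)$ is a curve on which $\mathcal O(i,j)$ has degree $3i+5j$ and $\mathcal O(5m,-3m)$ has no sections.

*Proof.* By semicontinuity, one example suffices. Fix $A$ and put $K=A^\perp$. The flags with $F_1\subset K$ form a $\mathbb P^3$-bundle over $\mathbb P(K)=\mathbb P^2$. This bundle maps onto the hyperplane section of $\mathrm{Gr}(2,5)$ defined by $\bigwedge^2A$, isomorphically away from the plane $\mathrm{Gr}(2,K)$.

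Three general Plücker hyperplanes miss that plane. By Bertini's theorem, they cut out a smooth surface $\Sigma$, isomorphic to a linear section of $\mathrm{Gr}(2,5)$. This is a quintic del Pezzo surface, and the Plücker hyperplanes cut out its complete anticanonical system.

The projection $\Sigma\to\mathbb P(K)$ is surjective with linear fibres, hence birational. It is therefore the blow-up of four points $p_1,\dots,p_4$, no three collinear. Thus the strict transform of any smooth cubic $E$ through these points is a curve $\Gamma(A,\Omega)$. If $h$ is the line class on $E$, then
$$\mathcal O(1,0)=h,\qquad\mathcal O(0,1)=3h-\sum p_i,\qquad\mathcal O(5,-3)=3\sum p_i-4h.$$

All such quadruples of points are projectively equivalent. We may therefore start with any smooth cubic and take four general points on it. Multiplication by $3m$ on an elliptic curve is finite, so $m(3\sum p_i-4h)$ is then a nontrivial class of degree zero. ∎

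**Lemma 7.** For a general pair $(A,\Omega)$, there are a point $s\in S$ and an isomorphism $V\cong F_5$ identifying $\Gamma(A,\Omega)$ with $\Gamma_s$.

*Proof.* A general $\mathbb P^4\subset\mathbb P(\bigwedge^2V^*)$ meets the Grassmannian in a curve spanning that $\mathbb P^4$. So $\Omega$ is spanned by decomposable forms for a general pair. Consequently the rational map
$$(A,A_1,A_2,A_3,\omega)\longmapsto\Bigl(A,\ \textstyle\bigwedge^2A+\bigwedge^2A_1+\bigwedge^2A_2+\bigwedge^2A_3+k\omega\Bigr)$$
is dominant. Here the $A_i$ are planes in $V^*$ and $\omega$ is an arbitrary 2-form. We may assume this tuple is general.

In the three-dimensional space $W=V^*/A_3$, the images of $A,A_1,A_2$ are three general planes. Let $f_2$ span $A_1\cap(A+A_3)$, and let $f_3$ span $A_2\cap(A+A_3)$. Then
$$A\subset\langle f_2,f_3\rangle+A_3.$$

The three lines $\bigwedge^2A_1$, $\bigwedge^2A_2$ and $k(f_2\wedge f_3)$ have independent images in $\bigwedge^2W$. Hence the quotient of $\bigwedge^2V^*$ by these lines and $\bigwedge^2A_3$ is identified with $W\otimes A_3$.

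The image of $\omega$ in this quotient is a general tensor, of rank two. Its first factors span a general plane in $W$. This plane has a basis consisting of the images of some $f_1\in A_1\setminus kf_2$ and some $f_4\in A_2\setminus kf_3$. For a suitable basis $f_5,f_6$ of $A_3$, we then have
$$\omega\equiv f_4\wedge f_5+f_6\wedge f_1$$
modulo $f_1\wedge f_2$, $f_2\wedge f_3$, $f_3\wedge f_4$ and $f_5\wedge f_6$.

The six forms $f_i$ embed $V$ as a hyperplane $F_5\subset k^6$. The two equations from $A$ are combinations of $f_2,f_3,f_5,f_6$. The four equations from the $\bigwedge^2A_i$ and $\omega$ are combinations of the $f_i\wedge f_{i+1}$. Take $\Lambda_{\alpha_1}$ and $\Lambda_{\alpha_2}$ to be the kernels of the two coefficient matrices. ∎

The classes of degree zero are the multiples of $\mathcal O(5,-3)$. Lemmas 6 and 7 therefore give condition 2, and **$R(G,U)$ is not finitely generated in type $E_7$.**

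## 5. Type $C_5$ in characteristic zero

Let $G=Sp_{10}$, and let $U$ be the subgroup of $U_0$ in which the block $A$ is symmetric. In the notation of §2, take
$$\Delta=\{\alpha_5\},\qquad\Theta=\{\alpha_1,\alpha_2\},\qquad J=\Pi\setminus\Delta.$$
Then $Y=\Phi=\mathrm{Fl}(1,2;5)$ and $\ell=(f_1^2,\dots,f_5^2)$, evaluated on $F_1$. Here $Y^\circ=Y$, and (∗) holds.

We may assume $k=\overline{\mathbb Q}$ and embed $k(S)$ in $\mathbb C$. Over $\mathbb C$, the generic fibre is the bundle $\mathbb P(\mathcal E)$ of lines in $\mathcal E=\mathcal O_C^5/\mathcal O_C(-1)$, where
$$C=\{[f]\in\mathbb P^4:(f_1^2,\dots,f_5^2)\in\Lambda\}.$$
The curve $C$ is a smooth intersection of three diagonal quadrics, so it is a canonical curve of genus five. We use two published results.

- On a non-hyperelliptic curve, the kernel of $H^0(K_C)\otimes\mathcal O_C\to K_C$ is stable [PR]. Hence its dual $\mathcal E$ is stable.
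- The projectivization of a stable bundle on a compact Riemann surface has a unique flat projective unitary connection compatible with its holomorphic structure [NS].

Suppose $R(G,U)$ is finitely generated. We derive a contradiction in three steps.

**Step 1: the holonomy of $\mathbb P(\mathcal E)$ is finite.** Let $h=F_1^\vee$ and $\xi=(F_2/F_1)^\vee$. Then $\theta=4\xi+h$ is the relative anticanonical class of $\mathbb P(\mathcal E)\to C$. The flat unitary structure gives $\theta$ a semipositive metric that is positive along the fibres. Thus $n\theta+h$ is ample for all $n\ge1$.

For each $p\in\Gamma_\eta$, the cone spanned by $M(p)$ contains all these ample classes. By Proposition 2 it is a closed rational polyhedral cone, so it contains $\theta$. Hence $M(p)$ contains a positive multiple of $\theta$. By quasi-compactness, some $n\theta$ with $n>0$ is base point free.

The direct image of $n\theta$ on $C$ is a flat unitary bundle with fibre $H^0(\mathbb P^3,\mathcal O(4n))$. Its holomorphic sections are flat. Restricted to one fibre, they therefore define a finite morphism from $\mathbb P^3$ that is invariant under the holonomy group. That group must be finite.

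**Step 2: five reflections.** The group $\{\pm1\}^5/\{\pm1\}$ of coordinate sign changes acts on $C$, with quotient $\mathbb P(\Lambda)\cong\mathbb P^1$. There are five branch points, one for each equation $f_i=0$. The corresponding inertia group is generated by the $i$th sign change.

This group also acts on $\mathbb P(\mathcal E)$, and it preserves the flat connection by uniqueness. The holonomy thus extends to a homomorphism from the orbifold fundamental group,
$$\langle c_1,\dots,c_5\mid c_i^2=1,\ c_1\cdots c_5=1\rangle\longrightarrow PGL_4(\mathbb C).$$
Its image is finite, because $\pi_1(C)$ has finite index.

At a point with $f_i=0$, the $i$th sign change acts on $\mathbb C^5/\mathbb Cf$ with eigenvalues $-1,1,1,1$. Hence the images of the $c_i$ lift to reflections $r_i\in GL_4(\mathbb C)$ of order two. They generate a finite group, since its projective image is finite and its determinants are $\pm1$. Their product is a scalar:
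$$r_1r_2r_3r_4r_5=\zeta,\qquad\zeta^4=-1.\tag{3}$$
Applying a field automorphism of $\mathbb C$ to the matrices, we may assume $\zeta=e^{\pi i/4}$. The resulting group is still finite, so we may also assume that the $r_i$ are unitary.

**Step 3: no such unitary reflections exist.** Let $v_i$ be a unit vector negated by $r_i$. Put $g=r_5r_4r_3=\zeta^{-1}r_1r_2$.

A product of three reflections of $\mathbb C^4$ fixes a nonzero vector, so $\zeta$ is an eigenvalue of $r_1r_2$. Since $r_1r_2$ fixes a plane pointwise and has determinant one, its eigenvalues are $1,1,\zeta,\zeta^{-1}$. Hence $g$ has eigenvalues $\zeta^{-1},\zeta^{-1},1,-i$, and
$$4|\langle v_1,v_2\rangle|^2=\operatorname{tr}(r_1r_2)=2+\sqrt2.$$

Relation (3) is invariant under cyclic permutation, so the same equality holds for every adjacent pair. With $v=v_4$, it follows that
$$r_3v=-v/\sqrt2+w,\qquad r_5v=-v/\sqrt2+w',$$
where $w,w'\perp v$ and $|w|=|w'|=1/\sqrt2$. Therefore
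$$\langle gv,v\rangle=\langle r_4r_3v,r_5v\rangle=-\tfrac12+\langle w,w'\rangle.$$
By the Cauchy–Schwarz inequality, this number is zero or has negative real part.

But $g$ is unitary, so $\langle gv,v\rangle$ lies in the convex hull of $1$, $e^{-\pi i/4}$ and $-i$. That triangle lies in the closed right half-plane and does not contain zero. This contradiction shows that **$R(Sp_{10},U)$ is not finitely generated.**

## 6. Proofs of Theorems B and C

**Lemma 8.** Let $G$ be semisimple and simply connected, and let $U\subset B$ be a $T$-stable unipotent subgroup. Let $G'$ be the derived group of a standard Levi subgroup. Then restriction $R(G,U)\to R(G',U\cap G')$ is surjective.

*Proof.* Let $\Pi'$ be the simple roots of $G'$. Extend a dominant weight $\lambda'$ of $G'$ to a dominant weight $\lambda$ of $G$. Restriction identifies the sum of the weight spaces of $H(\lambda)$ with weights in $\lambda-\mathbb Z\Pi'$ with the induced module $H_{G'}(\lambda')$ [Ja, II.5.21].

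Since $\lambda$ is the highest weight, every positive root subgroup outside $G'$ fixes this sum pointwise. Its $(U\cap G')$-invariant vectors are therefore $U$-invariant. ∎

*Proof of Theorem B.* Each listed diagram contains a subdiagram treated in §3, §4 or §5. Lemma 8 and (1) prove the theorem for simply connected simple groups.

In general, take a central isogeny $\widetilde G=G_1\times G_2\to G$. Here $G_1$ is the relevant simply connected simple group, and $U\subset G_1$ is our subgroup, which we identify with its image in $G$. The domain
$$k[\widetilde G]^U=k[G_1]^U\otimes k[G_2]$$
is graded by the finite character group of the kernel, and its degree zero part is $k[G]^U$.

Each nonzero graded piece embeds in $k[G]^U$ as an ideal, by multiplication with a suitable power of one of its nonzero elements. If $k[G]^U$ were finitely generated, then $k[\widetilde G]^U$ would be a finite module over it. Its quotient $k[G_1]^U$ would then be finitely generated, a contradiction. ∎

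*Proof of Theorem C.* The subgroups in question correspond to the strict partial orders $\prec$ on $\{1,\dots,n\}$: the entry $(i,j)$ is free exactly when $i\prec j$. The group $U_0$ corresponds to the poset on $a_1,\dots,a_5,b_1,\dots,b_5$ whose only relations are $a_i\prec b_j$ for $i\ne j$.

Suppose a poset contains an induced copy of this one that is *convex*, meaning that no outside element lies between two of its elements. Then some linear extension lists $a_1,\dots,a_5,b_1,\dots,b_5$ consecutively. By §3, Lemma 8 and (1), the corresponding subgroup is not Grosshans.

By the theorem of Kleitman and Rothschild [KR], all but a proportion $O(1/n)$ of the partial orders on $\{1,\dots,n\}$ admit a partition into three levels, with every covering relation going from one level to the next. Such an order is determined by the partition and two $0/1$ matrices, which record the relations between consecutive levels. Together these matrices have at most $n^2/4$ entries.

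Cover all but $O(n)$ of the entries by disjoint $5\times5$ blocks. A block with zeros on the diagonal and ones elsewhere gives a convex copy of the poset of $U_0$. For a Grosshans subgroup, every block must avoid this pattern. The number of three-level orders giving Grosshans subgroups is therefore at most
$$3^n\,2^{O(n)}\,(2^{25}-1)^{n^2/100}=2^{(1/4-\varepsilon)n^2+O(n)}$$
for some $\varepsilon>0$.

There are at least $2^{\lfloor n^2/4\rfloor}$ partial orders in total, as one sees from those with two fixed levels of nearly equal size. The theorem follows. ∎
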